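\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{observation}{Observation}
\newtheorem{question}{Open Question}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\hop}{\operatorname{hop}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}
\title{Steiner Point Removal in Minor-Free Graphs:\\ Polynomial Distortion without Scattering Partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given a weighted graph $G$ and a set $K$ of terminals, the \textit{Steiner point removal} (SPR) problem asks for a minor $M$ of $G$ on the vertex set $K$ with small \textit{distortion} $\alpha$, meaning that for all $t,t'\in K$,
\[d_G(t,t')\leq d_M(t,t')\leq\alpha\cdot d_G(t,t')~.\]
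Chang et al.\ \cite{CCLMST24} proved that $K_r$-minor-free graphs admit distortion $2^{O(r\log r)}$. A polynomial bound was not known even in terms of the treewidth or the genus.

We prove that $K_r$-minor-free graphs admit distortion $O(r^4\log^6r)$, and that graphs of Euler genus $g$ admit distortion $O(\log^4g)$. The second bound is optimal up to the power of the logarithm. Both follow from new \textit{shortcut partitions}, whose hop bound for $K_r$-minor-free graphs is $O(r^2\log^3r/\epsilon)$ instead of $2^{O(r\log r)}/\epsilon$. The construction uses the method by which Elkin and Shabat \cite{ES25} trade stretch for size in tree covers: a theorem for general graphs is applied locally, to landmarks placed on a few shortest paths.

We also disprove the conjecture of Filtser \cite{Fil24} that minor-free graphs admit the stronger \textit{scattering partitions} with constant parameters. It fails already for unweighted graphs of treewidth $4$.
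\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Steiner Point Removal in Minor-Free Graphs}

Let $G=(V,E,w)$ be a connected undirected weighted graph, and let $K\subseteq V$ be a set of \textit{terminals}. In the \textit{Steiner point removal} problem (henceforth, SPR), one contracts edges of $G$ until only the terminals remain, and gives each remaining edge $\{t,t'\}$ the weight $d_G(t,t')$. The resulting graph $M$ excludes every minor that $G$ excludes. Its \textit{distortion} is the largest ratio $d_M(t,t')/d_G(t,t')$ over pairs of distinct terminals.

The problem goes back to Gupta \cite{Gup01}, who obtained distortion $8$ for trees. Chan et al.\ \cite{CXKR06} and Basu and Gupta \cite{BG08} raised the problem for graphs that exclude a fixed minor. Constant distortion was achieved for outerplanar graphs \cite{BG08}, for graphs of bounded pathwidth \cite{Fil24}, and for series-parallel graphs \cite{HL22}. Finally, Chang et al.\ \cite{CCLMST24} showed that every $K_r$-minor-free graph admits distortion $2^{O(r\log r)}$.

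This bound is far from the best lower bound. Chandrasekaran et al.\ \cite{CCCZ26}, improving upon Chen and Tan \cite{CT24}, gave instances with $O(|K|)$ edges that require distortion $\Omega(\sqrt{\log|K|})$. In terms of the excluded minor, this is only $\Omega(\sqrt{\log r})$. Moreover, every graph admits distortion $O(\log|K|)$ \cite{Fil19}, so the bound of \cite{CCLMST24} gives no advantage once $r$ reaches $\log\log|K|$. In contrast, padded decompositions of $K_r$-minor-free graphs have had parameters polynomial in $r$ since the work of Klein, Plotkin and Rao \cite{KPR93}.

\begin{question}\label{q:poly}
Does SPR in $K_r$-minor-free graphs admit distortion \textbf{polynomial} in $r$?
\end{question}

As far as we know, this was open even for graphs of treewidth $r$. Our main result (Theorem \ref{thm:SPR}) shows that distortion $O(r^4\log^6r)$ is always achievable. It also improves the bound $O(t^9)$ that follows from \cite{Fil24} for the much smaller class of graphs of pathwidth $t$.

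A graph of Euler genus $g$ excludes $K_r$ for some $r=O(\sqrt g)$, so \cite{CCLMST24} gives it distortion $2^{O(\sqrt g\log g)}$. For these graphs we obtain distortion $O(\log^4g)$. The instances of \cite{CCCZ26} have genus $O(|K|)$, and so only the power of the logarithm can be improved. Table \ref{table:SPR} lists the bounds.

\begin{table}[htbp]
\centering
\begin{tabular}{|l|l|l|}
\hline
\textbf{Graph Family} & \textbf{Distortion} & \textbf{Source}\\ \hline
$K_r$-minor-free graphs & $2^{O(r\log r)}$ & \cite{CCLMST24}\\
 & $\boldsymbol{O(r^4\log^6r)}$ & \textbf{New}\\
 & $\Omega(\sqrt{\log r})$ & from \cite{CCCZ26}\\ \hline
Treewidth $t$ & $2^{O(t\log t)}$ & from \cite{CCLMST24}\\
 & $\boldsymbol{O(t^4\log^6t)}$ & \textbf{New}\\ \hline
Pathwidth $t$ & $O(t^9)$ & from \cite{Fil24}\\
 & $\boldsymbol{O(t^4\log^6t)}$ & \textbf{New}\\ \hline
Euler genus $g$ & $2^{O(\sqrt g\log g)}$ & from \cite{CCLMST24}\\
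 & $\boldsymbol{O(\log^4g)}$ & \textbf{New}\\
 & $\Omega(\sqrt{\log g})$ & from \cite{CCCZ26}\\ \hline
\end{tabular}
\caption{Worst-case distortion for SPR. None of the bounds depends on the number of terminals.}
\label{table:SPR}
\end{table}

\subsection{Scattering Partitions and Shortcut Partitions}

Filtser \cite{Fil24} reduced SPR to the construction of \textit{scattering partitions}. In a $(\sigma,\tau,\Delta)$-scattering partition the clusters are connected and have weak diameter at most $\Delta$, and every shortest path of weight at most $\Delta/\sigma$ meets at most $\tau$ clusters. Such partitions exist with constant $\sigma,\tau$ for trees, cactus graphs and graphs of bounded pathwidth \cite{Fil24}, and for series-parallel graphs \cite{HL22}. Filtser conjectured a positive answer to the following question.

\begin{question}[Conjecture 1 in \cite{Fil24}]\label{q:scatter}
Does every graph family that excludes a fixed minor admit $(O(1),O(1),\Delta)$-scattering partitions for all $\Delta>0$?
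\end{question}

Chang et al.\ \cite{CCLMST23,CCLMST24} left this question open, and worked with \textit{shortcut partitions} instead. There, a short path may meet many clusters, but a few of them must suffice to walk from one of its endpoints to the other. For clusters of diameter $\epsilon\cdot diam(G)$, the hop bound of \cite{CCLMST24} is $2^{O(r\log r)}/\epsilon$. We reduce it to $O(r^2\log^3r/\epsilon)$, and to $O(\log^2g/\epsilon)$ for graphs of Euler genus $g$ (Theorems \ref{thm:minor} and \ref{thm:genus}).

We also show that the relaxation is necessary, since the answer to Question \ref{q:scatter} is negative. For all $\sigma,\tau$ there are an unweighted graph of treewidth at most $4$ and a scale $\Delta$ with no $(\sigma,\tau,\Delta)$-scattering partition (Theorem \ref{thm:scatter}). These graphs exclude $K_6$ as a minor. They are not planar, and they have many ties between shortest paths, as the definition in \cite{Fil24} permits. We do not settle the special cases of planar graphs and of graphs with unique shortest paths. We also leave open whether the distortion in Question \ref{q:poly} can be made polylogarithmic in $r$.

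\subsection{A Technical Overview}

The starting point is an idea from the tree covers of Elkin and Shabat \cite{ES25}. Take $\pi$ shortest paths, and put universal landmarks on them at spacing $\rho$. There may be very many landmarks, but a ball of radius $a\rho$ contains only $O(a\pi)$ of them. Hence a theorem for general $n$-vertex graphs can be applied locally, with $n$ replaced by roughly $\pi$. In \cite{ES25} this is a metric Ramsey theorem, and it is localized by a clustered coloring. We apply the principle to the strong sparse partitions of general graphs \cite{MPX13,Fil24}, and localize by the local lemma. This covers the paths by disjoint connected sets of diameter $O(\rho\log\pi)$, of which every $\rho$-ball meets only $O(\log\pi)$. The genus bound follows from this and the planar case, since deleting $2g$ shortest paths makes the graph planar.

For $K_r$-minor-free graphs we build on the buffered cop decomposition of \cite{CCLMST24}, which in turn builds on \cite{And86,AGGNT19}. It repeatedly creates a \textit{supernode} out of at most $r$ shortest paths in a component of unassigned vertices. Fewer than $r$ supernodes touch any such component. When a component loses contact with a supernode, the younger supernodes grow into it by one unit. Consider a path $P$ of weight at most $1$. Each unassigned stretch of $P$ may be split by a new supernode, and this may repeat to depth about $r$. Counting the clusters on $P$ in this way gives a bound exponential in $r$.

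We avoid this count by adding \textit{links}. If a short unassigned path joins two non-adjacent clusters, then the younger one absorbs the path. It is then enough to follow the first assigned vertex of $P$. Up to the last step, this vertex passes through fewer than $r$ supernodes, and the links connect each of them to the next.

Two difficulties arise. First, a link brings its cluster close to other clusters, which calls for more links. The links in such a chain lead to distinct clusters, and the landmark lemma shows that only $O(r\log r)$ clusters are within reach. Second, a link of an old supernode may block the growth of a young one. We therefore fix a single forest along which all the supernodes grow, let them act from the oldest to the youngest, and make each link absorb its descendants in this forest. The resulting clusters have diameter $\beta=O(r\log^2r)$, and $P$ is shortcut by $h=O(r\log r)$ hops.

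Earlier reductions to SPR \cite{Fil24,CCLMST24} use a separate partition for each scale of the distance to $K$, and the one in \cite{CCLMST24} raises the parameters to the power $13$. We instead divide the weight of each edge by its distance to $K$, which is a discrete form of the quasihyperbolic metric \cite{GP76}. One partition of the reweighted graph serves all the scales, and gives distortion $O(\beta^2h^2)$.

The counterexample to Question \ref{q:scatter} is independent of the rest. It is built by recursive edge substitution, as are the diamond graphs of \cite{GNRS04}. If a union of clusters contains many anchors along a shortest path, then it must contain all the shortest paths across most gaps between them. Our gadget uses this to push such a union farther and farther away. The union can stop only by missing an anchor, and the recursion collects many missed anchors on two shortest paths.

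\subsection{Related work}

For general graphs, Kamma et al.\ \cite{KKN15} gave the first polylogarithmic distortion, which was improved by Cheung \cite{Che18} and by Filtser \cite{Fil19}. Englert et al.\ \cite{EGKRTT14} studied distributions over minors, where only the \textit{expected} distortion of each pair is bounded, and derived them from padded decompositions. Conroy and Filtser \cite{CF25} showed that $K_r$-minor-free graphs have padding parameter $O(\log r)$, and sparse covers with polynomial parameters. Their clusters need not be connected, so they cannot be contracted to form a minor.

\subsection{Organization}

Section \ref{sec:Preliminaries} fixes notation and states the external facts that we use. Section \ref{sec:Definitions} defines the two kinds of partitions. Section \ref{sec:Landmarks} proves the landmark lemma, and Section \ref{sec:Partitions} uses it to construct shortcut partitions. Section \ref{sec:SPR} derives the bounds for SPR. Section \ref{sec:Counterexample} contains the counterexample.

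\section{Preliminaries}\label{sec:Preliminaries}

Graphs are finite and undirected, with positive edge weights. We write $w(P)$ for the weight of a path $P$, and $P[x,y]$ for its sub-path between $x$ and $y$. The closed ball of radius $a$ around $v$ is $B_G(v,a)$. The \textbf{weak diameter} of a vertex set $C$ is measured in $G$, and its \textbf{strong diameter} is the diameter of the induced graph $G[C]$. Two disjoint vertex sets are \textbf{adjacent} if an edge joins them.

\subsection{Terminal Minors and Genus}

\begin{definition}
Let $G=(V,E,w)$ be connected and let $\emptyset\neq K\subseteq V$. A \textbf{terminal minor} is given by a partition of $V$ into connected sets $\{V_t\}_{t\in K}$ with $t\in V_t$. It is the graph $M$ on $K$ that has an edge $\{t,t'\}$ of weight $d_G(t,t')$ whenever $V_t$ and $V_{t'}$ are adjacent. It has \textbf{distortion} $\alpha$ if $d_M(t,t')\leq\alpha\cdot d_G(t,t')$ for all $t,t'\in K$.
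\end{definition}

The inequality $d_M\geq d_G$ always holds, by the triangle inequality. The next fact is a standard consequence of the tree-cotree decomposition.

\begin{fact}[see \cite{Epp03}]\label{fact:genus}
Let $G$ be a connected graph of Euler genus at most $g$, with a rooted spanning tree. There are at most $2g$ paths in the tree, each starting at the root, such that deleting their vertices leaves a planar graph.
\end{fact}

\subsection{Probabilistic Tools}

\begin{fact}[Lov\'asz local lemma \cite{EL75,AS16}]\label{fact:LLL}
Suppose that each of finitely many events has probability at most $\theta$, and is mutually independent of all the other events except at most $D$. If $e\theta(D+1)\leq1$, then with positive probability none of them occurs.
\end{fact}

\begin{fact}[\cite{MPVX15}]\label{fact:exp}
Let $\delta_1,\dots,\delta_n$ be independent exponential variables of mean $1$, let $a_1,\dots,a_n$ be reals, let $b>0$, and let $m\geq1$ be an integer. The probability that more than $m$ of the values $\delta_i-a_i$ are within $b$ of their maximum is at most $(1-e^{-b})^m$.
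\end{fact}

\begin{proof}
Assume that $n>m$. Condition on the set of indices of the $m$ largest values, and on all the other values, the largest of which we call $\theta$. The $m$ largest values are then independent, each conditioned to exceed $\theta$. By memorylessness, each is at most $\theta+b$ with probability at most $1-e^{-b}$.
\end{proof}

\section{Partitions: Definitions and Basic Properties}\label{sec:Definitions}

The parts of a vertex partition are called \textbf{clusters}. The \textbf{cluster graph} has the clusters as its vertices, with an edge between every two adjacent clusters.

\begin{definition}[\cite{Fil24}]
A partition of a weighted graph is \textbf{$(\sigma,\tau,\Delta)$-scattering} if every cluster is connected and has weak diameter at most $\Delta$, and every shortest path of weight at most $\Delta/\sigma$ meets at most $\tau$ clusters.
\end{definition}

We use the following normalized form of the shortcut partitions of \cite{CCLMST23,CCLMST24}.

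\begin{definition}\label{def:shortcut}
Let $\beta,h\geq1$. A \textbf{$(\beta,h)$-shortcut partition} of a graph with weights in $(0,1]$ is a partition with the following properties.
\begin{enumerate}
\item Every cluster has strong diameter at most $\beta$.
\item For every path $P$ of weight at most $1$, the clusters of the endpoints of $P$ are joined in the cluster graph by a walk with at most $h$ edges, which visits only clusters that meet $P$.
\end{enumerate}
A graph is \textbf{$(\beta,h)$-partitionable} if each of its sub-graphs, with any weights in $(0,1]$, has a $(\beta,h)$-shortcut partition.
\end{definition}

\begin{observation}
Let $G$ be a weighted $(\beta,h)$-partitionable graph and let $\Delta>0$. There is a partition of $G$ into clusters of strong diameter at most $\Delta$, such that the clusters of the endpoints of any path $P$ are joined by a walk with $O(\beta h\lceil w(P)/\Delta\rceil)$ edges through clusters that meet $P$.
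\end{observation}

\begin{proof}
Scale so that $\Delta=\beta$, delete the edges heavier than $1$, and take a $(\beta,h)$-shortcut partition. Split $P$ greedily into at most $w(P)+1$ sub-paths of weight at most $1$, separated by single edges. Each sub-path costs at most $h$ hops, and each separating edge at most one.
\end{proof}

For $\Delta=\epsilon\cdot diam(G)$, this is a hop bound of $O(\beta h/\epsilon)$ in the terminology of \cite{CCLMST24}.

\section{Sparse Clustering around Shortest Paths}\label{sec:Landmarks}

The next lemma applies exponential-shift clustering \cite{MPX13} to universal landmarks, placed as in \cite{ES25}. The way the shifts are analyzed follows the sparse partitions of general and doubling graphs in \cite{Fil24}. Item (3) below concerns all the balls of the graph, although only the given paths are required to be covered.

\begin{lemma}\label{lemma:cores}
There is an absolute constant $c$ for which the following holds. Let $H$ be a connected weighted graph, and let $T$ be a union of at most $\pi$ shortest paths in $H$ with a common endpoint. Let $\rho>0$ and $m=\lceil c\ln(2\pi)\rceil$. There are pairwise disjoint vertex sets, called \textbf{cores}, such that
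\begin{enumerate}
\item the cores cover $T$, and each core meets $T$;
\item each core has strong diameter at most $2(m+1)\rho$;
\item every ball of radius $\rho$ in $H$ meets at most $m$ cores.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $d=d_H$. To \textit{mark} a shortest path that starts at $x$, choose for each integer $j\geq0$ its first vertex whose distance from $x$ lies in $[j\rho,(j+1)\rho)$, if there is one. Every vertex of the path is then within distance $\rho$, along the path, of a chosen vertex.

Mark the paths of $T$ from their common endpoint, and call the chosen vertices \textit{landmarks}. The distances from this endpoint to the vertices of a ball of radius $a\rho$ differ by at most $2a\rho$. Hence
\begin{equation}\label{eq:growth}
\text{a ball of radius $a\rho$ contains at most $(2a+2)\pi$ landmarks.}
\end{equation}
For every ordered pair $(x,x')$ of landmarks with $d(x,x')\leq m\rho$, including $x=x'$, fix a shortest path $P_{xx'}$ and mark it from $x$. Call the chosen vertices \textit{checkpoints}. Every landmark is a checkpoint. Each of these paths contributes at most $m+1$ checkpoints, so by (\ref{eq:growth}) a ball of radius $2(m+5)\rho$ contains $O(\pi^2m^3)$ checkpoints.

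Give each landmark $x$ an independent exponential variable $\delta_x$ of mean $1$, and let
\[\varphi_x(v)=\delta_x-d(x,v)/\rho~.\]
For a checkpoint $y$, let $\Lambda_y$ be the set of landmarks within distance $(m+5)\rho$ of $y$. We say that $y$ is \textit{bad} if $\delta_x>m$ for some $x\in\Lambda_y$, or if more than $m$ of the values $\{\varphi_x(y)\}_{x\in\Lambda_y}$ are within $10$ of their maximum. By (\ref{eq:growth}) and Fact \ref{fact:exp}, this has probability at most
\[(2m+12)\pi e^{-m}+(1-e^{-10})^m~.\]
The event depends only on the variables of $\Lambda_y$, so it shares variables with $O(\pi^2m^3)$ other events. Since $\pi\leq e^{m/c}$, the product of these two bounds is $O(m^4)\cdot e^{3m/c}(1-e^{-10})^m$. As $m\geq c\ln2$, this is arbitrarily small when $c$ is large. By Fact \ref{fact:LLL}, we can fix the variables so that no checkpoint is bad. Ties have probability zero, so we may also assume that $\varphi_x(v)\neq\varphi_{x'}(v)$ for all $v$ and all $x\neq x'$.

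Say that $x$ \textit{owns} $v$ if it maximizes $\varphi_x(v)$ among all the landmarks. In this case $x$ owns every vertex $z$ on a shortest $x$-$v$ path, since for $x'\neq x$,
\[\varphi_x(z)=\varphi_x(v)+d(z,v)/\rho>\varphi_{x'}(v)+d(z,v)/\rho\geq\varphi_{x'}(z)~.\]
If $x$ owns a landmark $x'$, then $\varphi_x(x')\geq\delta_{x'}\geq0$, and so $d(x,x')\leq\delta_x\rho\leq m\rho$. For each $x$ that owns some landmark, let $C_x$ be the union of the paths $P_{xx'}$ over the landmarks $x'$ that it owns. These sets are disjoint and cover the landmarks. Each $C_x$ contains $x\in T$, and $H[C_x]$ has radius at most $m\rho$ around $x$.

Attach the uncovered vertices of $T$ to these sets along a shortest-path forest of $T$, rooted at the covered vertices of $T$. The forest has depth at most $\rho$. The enlarged sets are the cores, and they satisfy Items (1) and (2).

If $B_H(v,\rho)$ meets the core of $x$, then $B_H(v,2\rho)$ meets $C_x$. Suppose that this happens for at least one $x$. Then there is a checkpoint $y$ with $d(v,y)\leq3\rho$. Now consider any $x$ and any $z\in C_x\cap B_H(v,2\rho)$. We have $d(y,z)\leq5\rho$ and $d(x,z)\leq m\rho$, so $x\in\Lambda_y$. Moreover, for every landmark $x'$,
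\[\varphi_x(y)\geq\varphi_x(z)-5\geq\varphi_{x'}(z)-5\geq\varphi_{x'}(y)-10~.\]
As $y$ is not bad, there are at most $m$ such landmarks $x$. This proves Item (3).
\end{proof}

\section{Shortcut Partitions for Minor-Free Graphs}\label{sec:Partitions}

Let $r\geq3$, and let $G$ be a $K_r$-minor-free graph with weights in $(0,1]$. Let $m=O(\log r)$ be given by Lemma \ref{lemma:cores} for $\pi=r$, and set
\[\kappa=(r-1)m~,\qquad R=2\kappa+r~,\qquad\rho=2R+1~.\]

\subsection{The Construction}

A vertex is \textbf{free} until it is assigned to a cluster, and assignments are never changed. Clusters are created in groups, called \textbf{supernodes}. We identify a supernode with the union of its clusters, and compare the ages of supernodes by their creation times.

The construction is recursive. A call receives a connected component $H$ of the graph induced by the free vertices, and a list $\cA$ of supernodes. The initial calls receive the components of $G$, with empty lists. Throughout a call, $H$ denotes the vertex set that the call received. The call performs one \textbf{step}, in which some supernodes take one \textbf{turn} each. Every turn ends with the following procedure, which refers to a rooted forest $F$ fixed at the start of the step.

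\paragraph{Linking a supernode $Z$.} Suppose that $C$ is a cluster of $Z$, that $C'$ is another cluster of $Z$ or a cluster of an older supernode, and that $C,C'$ are not adjacent. Suppose also that they are joined by a path of weight at most $1$ whose interior vertices are free and lie in $H$. Then add to $C$ these interior vertices, and all their free descendants in $F$. We call this a \textbf{link} with \textbf{target} $C'$. Repeat until no link is possible.

\medskip
There are two kinds of steps.

\paragraph{Creation step.} This step is performed if every member of $\cA$ is adjacent to $H$. Choose a root in $H$. For each member of $\cA$, take a shortest path in $G[H]$ from the root to a neighbor of that member. Let $T$ be the union of these paths, or the root alone if $\cA$ is empty. Let $F$ be empty.

A new supernode $Z$ takes the only turn. Its clusters are initialized to the cores given by Lemma \ref{lemma:cores} for $G[H]$, $T$ and $\rho$, and then $Z$ is linked. Set $\cA'=\cA\cup\{Z\}$. We record $\dom(Z)=H$ and $\cA(Z)=\cA'$.

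\paragraph{Growth step.} Otherwise, choose $W\in\cA$ that is not adjacent to $H$. The members of $\cA$ that are younger than $W$ are \textbf{active}. Consider the paths of weight at most $1$ that start in an active supernode and have all their other vertices in $H$. Let $F$ be a shortest-path forest of such paths, which is rooted at the vertices of the active supernodes and spans every vertex that such a path reaches.

The active supernodes take turns from the oldest to the youngest. In the turn of $Z$, each cluster of $Z$ first receives all the free descendants of the roots that it contains. We call this an \textbf{expansion}. Then $Z$ is linked. After all the turns, set $\cA'=\cA\setminus\{W\}$.

\medskip
After either step, we recurse with the list $\cA'$ on each connected component of the vertices of $H$ that are still free. The process terminates, since every link and every creation step assigns a vertex, and every growth step shortens the list.

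Every expansion and link preserves the following property: if a non-root vertex of $F$ is assigned, then so are all its descendants. Therefore, a cluster that receives a free descendant of a vertex also receives the path of $F$ that leads to it from that vertex. In particular, clusters stay connected. Note also that every vertex of $F$ is assigned by the end of the step.

\begin{lemma}\label{lemma:lists}
Every call $(H,\cA)$ has the following properties.
\begin{enumerate}
\item Every supernode that is adjacent to $H$ at the start of the call belongs to $\cA$.
\item The members of $\cA\cup\cA'$ are connected and pairwise adjacent. Hence $|\cA\cup\cA'|\leq r-1$.
\item If $Z\in\cA\cup\cA'$, then $H\cup Z\subseteq\dom(Z)$, and every member of $\cA$ older than $Z$ is in $\cA(Z)$. Also, $\dom(Z)\subseteq\dom(Z')$ for every $Z'\in\cA(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction along the recursion. Calls on other branches assign no vertex that is in $H$ or adjacent to $H$. In a step on $H$, only members of $\cA'$ gain vertices, and a supernode that leaves the list is not adjacent to $H$. This gives Item (1).

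A new supernode is connected, because its cores are connected, meet $T$ and cover $T$. It is adjacent to all the members of $\cA$ by the choice of $T$. Expansions and links preserve connectivity and adjacency. Since $G$ has no $K_r$ minor, Item (2) follows.

A supernode appears in lists, and gains vertices, only in the call that creates it and in descendants of that call. A list gains only newly created supernodes. These two facts give Item (3).
\end{proof}

\subsection{The Diameter of the Clusters}

Let $v$ be a vertex of a cluster $C$ that is outside its core. We define the \textbf{predecessor} of $v$ as follows. If $v$ was added by an expansion, it is the root of the tree of $F$ that contains $v$. If $v$ was added by a link, it is the endpoint in $C$ of the path of that link. The predecessor was assigned before $v$. It is joined to $v$ inside $C$ by a path of weight at most $1$ in the first case, and at most $2$ in the second. Following predecessors until the core is reached gives the \textbf{chain} of $v$.

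\begin{lemma}\label{lemma:radius}
At all times, every vertex of a cluster $C$ is within distance $R$ of the core of $C$ in $G[C]$. Consequently, for every supernode $Z$, every ball of radius $R+1$ in $G[\dom(Z)]$ meets at most $m$ clusters of $Z$.
\end{lemma}

\begin{proof}
At any given time, the first assertion implies the second, by Item (3) of Lemma \ref{lemma:cores}, since $Z\subseteq\dom(Z)$ and $\rho=2R+1$. For the first assertion, we show that every chain uses at most $r-2$ expansions and at most $\kappa$ links. Let $C$ be a cluster of a supernode $Z$.

Suppose that $v\in C$ is assigned in a call on $H$ and has a predecessor. The predecessor lies in $H$ or has a neighbor in $H$. If it is outside $H$, then it was assigned while all of $H$ was free, by a call whose component contained $H$. This call is a proper ancestor of the current one. The predecessor in an expansion is always outside $H$. Thus, the expansions of a chain occur in distinct growth steps on one branch of the recursion. The supernode $Z$ is active in each of them, so each removes a member of $\cA(Z)\setminus\{Z\}$ from the list. A removed supernode does not return on this branch, and hence there are at most $r-2$ expansions.

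Now suppose that some link is the first to create a chain with $\kappa+1$ links, and that this chain is in $C$. Just before this link is performed, both assertions hold. Let $v_0$ be the core vertex at which the chain ends. The $\kappa+1$ targets are distinct, since a link makes $C$ adjacent to its target. By Lemma \ref{lemma:lists}, they belong to supernodes in $\cA(Z)$.

The path of each of these links starts at a vertex of the chain that is within distance $R$ of $v_0$ in $G[C]$, and its interior lies in $\dom(Z)$. So if its target belongs to $Z'$, then this target meets the ball of radius $R+1$ around $v_0$ in $G[\dom(Z')]$. There are at most $m$ such targets for each $Z'\in\cA(Z)$. This gives $\kappa+1\leq(r-1)m$, a contradiction.
\end{proof}

\subsection{The Number of Hops}

Fix a path $P$ of weight at most $1$, with endpoints $u,v$. For vertices $x,y$ of $P$, let $\hop(x,y)$ be the distance between their clusters in the final cluster graph, restricted to the clusters that meet $P$. Clusters that are adjacent at some time remain adjacent. The stopping rule of the linking procedure gives the following.

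\begin{observation}\label{obs:gap}
Consider the end of a turn of $Z$ in a call on $H$. Let $x,y$ be vertices of $P$, where $x$ is in $Z$, and $y$ is in $Z$ or in an older supernode. If the interior vertices of $P[x,y]$ are free and lie in $H$, then the clusters of $x$ and $y$ are equal or adjacent.
\end{observation}

\begin{lemma}\label{lemma:hops}
We have $\hop(u,v)\leq4rm$.
\end{lemma}

\begin{proof}
Consider the first turn that assigns a vertex of $P$, and let $Z_1$ be the supernode that takes it. All of $P$ lies in the component of this call. Let $x_1$ and $y_1$ be the assigned vertices of $P$ that are closest along $P$ to $u$ and to $v$, respectively, at the end of the turn. By Observation \ref{obs:gap}, consecutive assigned vertices of $P$ lie in equal or adjacent clusters. By Lemma \ref{lemma:radius}, they lie in at most $m$ different clusters. Hence $\hop(x_1,y_1)\leq m$. By symmetry, it suffices to prove that $\hop(u,x_1)\leq(2r-3)m$.

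From this turn on, the \textit{front} is the assigned vertex of $P$ that is closest to $u$ along $P$. We examine it between turns. The part of $P$ before the front is free and connected, so the front changes only in steps whose component contains $u$. Call such a step \textit{final} if it is a growth step, and at its start the front exists and lies in an active supernode. In a final step $u$ belongs to $F$, and is therefore assigned. Let $x_1,x_2,\dots,x_j$ be the successive fronts up to the start of the final step. If there is no final step, list all the fronts, so that $x_j=u$. Let $Z_i$ be the supernode of $x_i$.

We claim that each $Z_{i+1}$ is younger than $Z_i$, and that no $Z_i$ is removed from the list in a non-final step whose component contains $u$. Consider first the step in which $x_1$ is assigned. Its later turns are taken by successively younger supernodes, and it can remove only a supernode older than $Z_1$.

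Next, consider a later non-final step on a component $H\ni u$, and let $x_i$ be the front at its start. Then $Z_i$ is adjacent to $H$, so it is in the list. A creation step removes nothing, and its only turn is taken by a supernode younger than $Z_i$. In a growth step, $Z_i\neq W$ since $W$ is not adjacent to $H$, and $Z_i$ is not active since the step is not final. So $W$ is younger than all of $Z_1,\dots,Z_i$. The turns of this step are taken by supernodes younger than $W$, from the oldest to the youngest. This proves the claim.

It follows that $Z_1,\dots,Z_j$ are distinct members of one list, namely the list produced by the step that assigns $x_j$. Thus $j\leq r-1$. For $i<j$, all the vertices of $P[x_{i+1},x_i]$ other than $x_i$ were free before the turn in which $Z_{i+1}$ received $x_{i+1}$. At the end of this turn, the assigned vertices of this sub-path lie in the cluster of $x_i$ and in at most $m$ clusters of $Z_{i+1}$. By Observation \ref{obs:gap}, $\hop(x_{i+1},x_i)\leq m$. Altogether, $\hop(x_j,x_1)\leq(r-2)m$.

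It remains to handle the final step, if there is one. Let $H$ be its component, and let $Q=P[u,x_j]$. All the vertices of $Q$ except $x_j$ lie in $H$. At the end of the step, $u$ is assigned, and every assigned vertex of $Q$ is in an active supernode. Let $x,y$ be consecutive assigned vertices of $Q$ at this time, and let $Z$ be the younger of their supernodes, or the common one. At the end of the turn of $Z$, both $x$ and $y$ were already assigned, and the vertices between them were free. By Observation \ref{obs:gap}, their clusters are equal or adjacent. By Lemma \ref{lemma:radius}, the path $Q-x_j$ meets at most $m$ clusters of each active supernode. Hence $\hop(u,x_j)\leq(r-1)m$, which completes the proof.
\end{proof}

By Lemmas \ref{lemma:cores} and \ref{lemma:radius}, every cluster has strong diameter at most $2(m+1)\rho+2R=O(r\log^2r)$. Since sub-graphs of $K_r$-minor-free graphs are $K_r$-minor-free, we have proved the following.

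\begin{theorem}\label{thm:minor}
For every $r\geq3$, every $K_r$-minor-free graph is $(O(r\log^2r),O(r\log r))$-partitionable.
\end{theorem}

\subsection{Graphs of Bounded Genus}

Here a single application of Lemma \ref{lemma:cores} accounts for all the dependence on the genus.

\begin{theorem}\label{thm:genus}
For every $g\geq2$, every graph of Euler genus at most $g$ is $(O(\log g),O(\log g))$-partitionable.
\end{theorem}

\begin{proof}
The family is closed under taking sub-graphs, so it suffices to partition a connected member of it with weights in $(0,1]$. Apply Fact \ref{fact:genus} to a shortest paths tree, and let $T$ be the union of the root and the resulting paths. Apply Lemma \ref{lemma:cores} to $T$, with $\pi=2g$ and $\rho=1$, so that now $m=O(\log g)$. Deleting the cores leaves a planar graph. By Theorem \ref{thm:minor} with $r=5$, this graph has a $(\beta_0,h_0)$-shortcut partition, for absolute constants $\beta_0,h_0$. Its clusters, together with the cores, form a partition of strong diameter $O(\log g)$.

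A path $P$ of weight at most $1$ meets at most $m$ cores. Traverse $P$, and whenever a core is entered, skip to the last vertex of $P$ in that core. This visits at most $m$ cores, and at most $m+1$ sub-paths of the planar graph. Each of these sub-paths costs at most $h_0$ hops. The total is at most $(m+1)h_0+2m=O(\log g)$.
\end{proof}

\section{Steiner Point Removal}\label{sec:SPR}

\begin{lemma}\label{lemma:reduction}
Let $G=(V,E,w)$ be a connected $(\beta,h)$-partitionable graph with arbitrary positive weights, and let $\emptyset\neq K\subseteq V$. There is a terminal minor with distortion $O(\beta^2h^2)$.
\end{lemma}

\begin{proof}
Let $f(v)=d_G(v,K)$ and $\eta=\frac1{2\beta}$. Call an edge $\{x,y\}$ \textit{short} if $w(x,y)\leq\eta\min\{f(x),f(y)\}$. Let $G'$ be the graph on $V$ formed by the short edges, with the weights
\[w'(x,y)=\frac{w(x,y)}{\eta\min\{f(x),f(y)\}}\in(0,1]~.\]
Take a $(\beta,h)$-shortcut partition of $G'$, and let $C_v$ be the cluster of $v$. Terminals are isolated in $G'$, so they form singleton clusters, with which we identify them. For a cluster $C$, let $f(C)=\min_{v\in C}f(v)$.

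A short edge satisfies $|\ln f(x)-\ln f(y)|\leq\eta\, w'(x,y)$. Hence $f\leq e^{\eta\beta}f(C)\leq2f(C)$ throughout a cluster $C$. Every short edge with an endpoint in $C$ therefore has $w\leq2\eta f(C)\,w'$. In particular, under the original weights,
\begin{equation}\label{eq:small}
\text{$C$ has diameter at most $f(C)$, and short edges at $C$ have weight at most $f(C)$.}
\end{equation}

Let $\hat G$ be obtained from $G$ by contracting the clusters. Every edge $\{x,y\}$ of $G$ between different clusters, short or not, gives an edge of $\hat G$ with weight
\[\hat w(x,y)=w(x,y)+f(C_x)+f(C_y)~.\]
By (\ref{eq:small}), we have $d_G(t,t')\leq d_{\hat G}(t,t')$ for all $t,t'\in K$. In the other direction, we show that for $D=31\beta h$, every $u\in V$ and every $t\in K$,
\begin{equation}\label{eq:upper}
d_{\hat G}(C_u,t)\leq D\cdot d_G(u,t)~.
\end{equation}

Let $P$ be a shortest $u$-$t$ path in $G$, and let $x\neq t$ be a vertex of $P$. Let $y$ be the last vertex of $P[x,t]$ with $w(P[x,y])\leq\eta f(x)/2$. Since $f(x)\leq w(P[x,t])$, we have $y\neq t$. Let $z$ be the vertex that follows $y$, and let $\ell=w(P[x,z])$. Then $f(x)\leq2\ell/\eta=4\beta\ell$.

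On $P[x,y]$, the values of $f$ lie between $f(x)/2$ and $3f(x)/2$. So this sub-path, which may be a single vertex, lies in $G'$ and has $w'$-weight at most $1$. Thus $C_x$ and $C_y$ are joined by a walk of at most $h$ short edges, through clusters $C$ with $f(C)\leq3f(x)/2$. By (\ref{eq:small}), each of these edges has $\hat w$-weight at most $5f(x)$. The edge $\{y,z\}$ costs at most $\ell+2(f(x)+\ell)$. Therefore,
\[d_{\hat G}(C_x,C_z)\leq(5h+2)f(x)+3\ell\leq D\ell~.\]
Starting with $x=u$, and continuing from $z$ each time, we obtain (\ref{eq:upper}).

Take a shortest-path forest of $\hat G$ rooted at $K$, and let $V_t$ be the union of the clusters in the tree of $t$. These sets are connected in $G$, so they define a terminal minor $M$. Applying (\ref{eq:upper}) to a vertex of $C$ that minimizes $f$, we see that each cluster $C$ is within distance $Df(C)$ of its root in $\hat G$. Consider an edge $e$ of $\hat G$ between clusters $C,C'$ with different roots $s,s'$. Then $\{s,s'\}$ is an edge of $M$, and its weight is
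\[d_G(s,s')\leq d_{\hat G}(s,s')\leq Df(C)+\hat w(e)+Df(C')\leq(D+1)\hat w(e)~.\]
Summing along a shortest $t$-$t'$ path in $\hat G$, and using (\ref{eq:upper}) again, we get $d_M(t,t')\leq D(D+1)\,d_G(t,t')$.
\end{proof}

Theorems \ref{thm:minor} and \ref{thm:genus} give $\beta h=O(r^2\log^3r)$ and $\beta h=O(\log^2g)$, respectively. A graph of treewidth $t$ excludes $K_{t+2}$ as a minor. Hence Lemma \ref{lemma:reduction} yields our main result.

\begin{theorem}\label{thm:SPR}
Let $G$ be a connected weighted graph, with any non-empty set of terminals.
\begin{enumerate}
\item If $G$ is $K_r$-minor-free, $r\geq3$, then it has a terminal minor with distortion $O(r^4\log^6r)$.
\item If $G$ has treewidth at most $t$, $t\geq2$, then it has a terminal minor with distortion $O(t^4\log^6t)$.
\item If $G$ has Euler genus at most $g$, $g\geq2$, then it has a terminal minor with distortion $O(\log^4g)$.
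\end{enumerate}
\end{theorem}

\section{Minor-Free Graphs without Scattering Partitions}\label{sec:Counterexample}

A \textbf{gadget} is a connected graph $G$ with rational weights and two \textbf{poles} $p,q$, such that $d_G(p,q)=1$, and $G$ together with the edge $\{p,q\}$ has treewidth at most $4$. Let $I(G)$ be the set of vertices that lie on shortest $p$-$q$ paths. For a vertex set $U$ and a path $P$, let $k_U(P)$ be the number of connected components of $G-U$ that meet $P$.

\begin{lemma}\label{lemma:gadget}
For all integers $j\geq0$ and $N,D\geq1$ there is a gadget $G$, such that every set $U$ with $I(G)\subseteq U\subseteq B_G(p,D)$ satisfies one of the following.
\begin{enumerate}
\item[(A)] Some shortest path $P$ with both endpoints in $U$ has $k_U(P)\geq N$.
\item[(B)] For some $x\in U$, there are a shortest $p$-$x$ path $P$ and a shortest $q$-$x$ path $Q$ with $k_U(P)+k_U(Q)\geq j$.
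\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $j$. For $j=0$, take a single edge. Suppose that the lemma holds for $j$, and let $N,D$ be given. Set $L=3N$ and $D'=(4L+1)D$, and let $G'$ be the gadget for $j,N,D'$. We construct a graph with $d(p,q)=4L+1$, and prove the assertion for $j+1$ and the radius $D'$. Dividing all the weights by $4L+1$ then gives the required gadget.

\paragraph{The frame.} We first build a graph $\Gamma$, in which each vertex $x$ has a label $(a(x),b(x))$. For $s\geq0$, define
\[(a_{2s},b_{2s})=(2L+s,\;2L+s)~,\qquad(a_{2s+1},b_{2s+1})=(L+s,\;3L+s+1)~.\]
A \textit{cell} of depth $i$ is an edge $uv$ of weight $1$, where $u$ has the label $(a_i,b_i+1)$ and $v$ has the label $(a_i+1,b_i)$. Its \textit{hub} is $u$ if $i$ is even, and $v$ if $i$ is odd.

Start with one cell of depth $0$. For every cell of depth $i<2D'$, add its \textit{row}, which is a path
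\[y_0,\;u_1,v_1,\;y_1,\;u_2,v_2,\;y_2,\;\dots,\;u_N,v_N,\;y_N\]
on new vertices, with $3N$ edges of weight $1$. The edges $u_1v_1,\dots,u_Nv_N$ are cells of depth $i+1$, called the \textit{children} of the given cell. The vertices $y_0,\dots,y_N$ are its \textit{anchors}. Each anchor has the label $(a_{i+1},b_{i+1})$, and is joined to the hub of the given cell by an edge of weight $L$. Finally, add poles $p,q$ with the labels $(0,4L+1)$ and $(4L+1,0)$. Join every other vertex $x$ to $p$ with weight $a(x)$, and to $q$ with weight $b(x)$.

Across any edge, each coordinate of the label changes by at most the weight of the edge. For edges of weight $1$ this is immediate. From a hub to an anchor, the label changes by $(-L,L)$ if $i$ is even, and by $(L,-L)$ if $i$ is odd. For edges at the poles, it holds because every other vertex has $a+b\geq4L+1$ and $|a-b|\leq2L+2\leq4L+1$. It follows that $d_\Gamma(p,x)=a(x)$ and $d_\Gamma(q,x)=b(x)$ for $x\neq p,q$. It also follows that $d_\Gamma(p,q)=4L+1$, and that this distance is attained through the cell of depth $0$. The frame has the following properties.

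\begin{enumerate}
\item[(F1)] Every cell $uv$ has $d_\Gamma(p,v)=d_\Gamma(p,u)+1$ and $d_\Gamma(q,u)=d_\Gamma(q,v)+1$.
\item[(F2)] Let $y$ be an anchor of a cell $uv$. Then $(p,y,u)$ is a shortest path if the depth of the cell is even, and $(q,y,v)$ is a shortest path if it is odd.
\item[(F3)] Every row is a shortest path. Indeed, its weight is $L$, and every other edge at its vertices has weight at least $L$.
\item[(F4)] Deleting $p$, $q$ and the anchors of a cell leaves its children in $N$ different components.
\end{enumerate}

\paragraph{The gadget.} Obtain $G$ by replacing every cell $uv$ with a copy of $G'$, whose first pole is $u$ and whose second pole is $v$. This preserves the distances between the vertices of $\Gamma$, and the distances inside each copy. By (F1), every vertex $x$ of the copy at $uv$ satisfies
\begin{equation}\label{eq:concat}
d_G(p,x)=d_G(p,u)+d_{G'}(u,x)~,\qquad d_G(q,x)=d_G(q,v)+d_{G'}(v,x)~.
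\end{equation}

A row together with its hub is a path plus one vertex, and has treewidth at most $2$. The graph $\Gamma-\{p,q\}$ is obtained from one edge by repeatedly attaching such graphs at single vertices, so it also has treewidth at most $2$. Adding $p,q$ to every bag gives a decomposition of width at most $4$ that also covers the edge $\{p,q\}$. The copies of $G'$ are glued along edges, and the poles of each copy share a bag of its own decomposition. So the width remains at most $4$.

\paragraph{The set $U$.} Let $I(G)\subseteq U\subseteq B_G(p,D')$. Call a cell \textit{full} if $U$ contains the set $I(G')$ of its copy. The cell of depth $0$ is full, since it lies on a shortest $p$-$q$ path. No cell of depth $2D'$ is full, since $a_{2D'}>D'$. Let $uv$ be a full cell of maximum depth. It has a row, and none of its children is full.

Suppose first that all the anchors of $uv$ are in $U$. In the copy of each child, choose a shortest path between the poles that contains a vertex outside $U$. By (F3), substituting these paths into the row gives a shortest $y_0$-$y_N$ path in $G$. Since $p,q\in U$, property (F4) shows that this path meets at least $N$ components of $G-U$. So (A) holds.

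Otherwise, some anchor $y$ of $uv$ is outside $U$. Let $U'$ be the part of $U$ in the copy at $uv$. It contains $I(G')$, and by (\ref{eq:concat}) it is contained in $B_{G'}(u,D')$. So the induction hypothesis applies to $U'$. Since $u,v\in U$, the components of $G'-U'$ are components of $G-U$. If (A) holds in the copy, then it holds in $G$.

If (B) holds in the copy, we get $x\in U'$ and shortest paths $P'$ from $u$ to $x$ and $Q'$ from $v$ to $x$, with $k_U(P')+k_U(Q')\geq j$. Prepend to them a shortest $p$-$u$ path and a shortest $q$-$v$ path, respectively. By (F2), we can choose one of these through $y$. By (\ref{eq:concat}), both extended paths are shortest. The component of $y$ in $G-U$ is outside the copy, so the sum increases by at least $1$. Thus (B) holds with $j+1$.
\end{proof}

\begin{theorem}\label{thm:scatter}
For all $\sigma,\tau\geq1$ there are an unweighted graph of treewidth at most $4$ and a number $\Delta>0$, such that the graph has no $(\sigma,\tau,\Delta)$-scattering partition.
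\end{theorem}

\begin{proof}
Choose an integer $N>(4\sigma+1)\tau$, and let $G$ be the gadget of Lemma \ref{lemma:gadget} for $j=2N$ and $D=2$. Suppose that $G$ has a $(\sigma,\tau,1)$-scattering partition. Let $U$ be the union of the clusters that meet $I(G)$. Then $I(G)\subseteq U\subseteq B_G(p,2)$. In both cases of the lemma, there is a shortest path $P$ with endpoints in $U$ and with $k_U(P)\geq N$. Each cluster outside $U$ is connected, so it lies in one component of $G-U$. Hence $P$ meets at least $N$ clusters.

On the other hand, $w(P)\leq4$. So the vertices of $P$ can be split into at most $4\sigma+1$ sub-paths of weight at most $1/\sigma$. Each of them is a shortest path, and meets at most $\tau$ clusters. This contradicts the choice of $N$.

Finally, multiply the weights by an integer $\Delta$ that makes them integral, and subdivide the edges into edges of weight $1$. The treewidth remains at most $4$. A $(\sigma,\tau,\Delta)$-scattering partition of this graph would restrict, on the original vertices, to a $(\sigma,\tau,1)$-scattering partition of $G$.
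\end{proof}

\end{document}
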